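\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,a4wide}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fL}{\mathfrak L}
\newcommand{\sa}{\mathsf a}
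\newcommand{\sI}{\mathsf I}
\newcommand{\bC}{\mathbf C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title[Instantons on ALE spaces and Nahm sums]
{Instantons on ALE spaces for simple groups, Macdonald polynomials, and Nahm sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the intersection Betti numbers of the Uhlenbeck spaces of framed $G$-instantons with trivial holonomy at infinity, for every simple group $G$ and every ALE space. The answer is a sum over labelings of the Dynkin graph of the ALE space by dominant coweights of $G$, with a value of a Macdonald polynomial on each edge. In the middle degree it reduces to the Nahm sum attached to the pair of Dynkin diagrams.
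\end{abstract}
\maketitle

\section{Introduction}

Moduli spaces of unitary instantons on an ALE space are quiver varieties \cite{KN}. In the early 1990s Nakajima found that their middle homology groups form integrable representations of the affine Lie algebra whose type is that of the ALE space \cite{Na94}. Vafa and Witten used the modularity of the resulting characters as a test of $S$-duality \cite{VW}. All Betti numbers were computed later \cite{Hausel,Mozgovoy}.

For other gauge groups one has to use singular Uhlenbeck spaces and their intersection cohomology. On $\CC^2$ it was computed in \cite{BFG}, and it is a module over a $\mathscr W$-algebra for $G$ of type ADE \cite{BFN}. For ALE spaces of type A, Braverman and Finkelberg formulated a description by the Langlands dual affine Lie algebra of $G$ \cite{BF1,BF2}. That description is tied to cyclic groups, and makes no prediction in types D and E. In \cite{Na25} Nakajima studies orthogonal and symplectic instantons as $\sigma$-quiver varieties, assuming that these are smooth. He singles out the singular case as an important problem, and points out that it is unknown which algebra should govern types D and E.

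In this paper we determine the intersection cohomology for every simple group $G$ and every ALE space $X$, when the holonomy at infinity is trivial. Let $\cU^n$ be the Uhlenbeck space with instanton number $n$. It has complex dimension $2nh^\vee$. We show that $\IH^*(\cU^n)$ vanishes in odd degrees, and give a closed formula for its Poincar\'e polynomial in Theorem~\ref{thm:main}. In the middle degree the formula becomes
\begin{equation}\label{eq:nahm}
 \sum_n \dim \IH^{2nh^\vee}(\cU^n)\,z^n
 =\sum_{(\nu_i)\in(\Lambda^+)^I}
 \frac{z^{\frac12\sum_{i,j}\bC_{ij}(\nu_i,\nu_j)}}
 {\prod_{i\in I}\prod_{\alpha\text{ simple}}(z_\alpha;z_\alpha)_{\la\alpha,\nu_i\ra}}.
\end{equation}
Here $(\bC_{ij})_{i,j\in I}$ is the Cartan matrix of $X$, $\Lambda^+$ is the set of dominant coweights of $G$, and $z_\alpha=z$ if $G$ is simply laced. See Theorem~\ref{thm:nahm}.

When $G$ is simply laced and adjoint, the right hand side is the \emph{Nahm sum} of the matrix $\bC\otimes\bC_G^{-1}$, where $\bC_G$ is the Cartan matrix of $G$. These sums, one for each pair of ADE diagrams, came from integrable field theory, and they are conjectured to be modular up to a power of $z$ \cite{Nahm,Zagier}. They also occur in \cite{CNV}. If one of the diagrams has type A, they are known from coset and parafermion conformal field theories \cite{KKMM,KNS,CF}. Formula \eqref{eq:nahm} gives all of them a common geometric meaning. It identifies their conjectural modularity with the prediction of $S$-duality on ALE spaces. It also gives the vacuum character that an analog of Nakajima's affine Lie algebra must have, for any $G$ and any $X$.

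The proof counts, over a finite field, $G$-bundles trivialized off the exceptional divisor. We sort them by their generic type along each exceptional curve. Because the singularity is rational, each of the resulting sums is an adelic integral. A curve contributes a product of Gindikin--Karpelevich factors. A point where two curves cross contributes a product of Cherednik's intertwiners, that is, a Macdonald polynomial. No torus action on $X$ is used in the count, so the trivalent vertex in types D and E needs no separate treatment.

Counting modifications along a \emph{single} curve by an affine Eisenstein series is due to Kapranov \cite{Kapranov}, following Yoshioka \cite{Yoshioka}. The idea that a count with fixed generic type factorizes into local terms which are Macdonald polynomials appears in Mellit's work on Higgs bundles \cite{Mellit}. Our formula has the same shape as those of refined Chern--Simons theory for Seifert manifolds \cite{AS}. For chains, Cherednik and Feigin \cite{CF} obtained Nahm sums from Macdonald polynomials at $t=0$.

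We do not treat nontrivial holonomy. We do not construct an algebra acting on the cohomology, nor do we prove that \eqref{eq:nahm} is modular.

The paper is organized as follows. In \S\ref{sec:mac} we recall Macdonald polynomials in the form in which they will arise. In \S\ref{sec:uhl} we introduce Uhlenbeck spaces. The count occupies \S\ref{sec:count}, and the main results are deduced in \S\ref{sec:main}. Examples are given in \S\ref{sec:ex}. In \S\ref{sec:app} we use the ADHM description to determine the local structure of Uhlenbeck spaces.

\subsection*{Convention}

Let $G$ be a split simple group of rank $r$, of any isogeny type, and $B=TN$ a Borel subgroup. Let $\Lambda$ be the cocharacter lattice of $T$, $W$ the Weyl group, $\Phi$ the set of roots, $\alpha_1,\dots,\alpha_r$ the simple roots, $\theta$ the highest root, $\rho$ half the sum of the positive roots, and $h^\vee=1+\la\rho,\theta^\vee\ra$. The invariant form on $\Lambda$ is normalized by $(\theta^\vee,\theta^\vee)=2$. We put
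\[
 d_\alpha=\tfrac12(\alpha^\vee,\alpha^\vee),\qquad z_\alpha=z^{d_\alpha},\qquad
 h_\alpha=\la\rho,\alpha^\vee\ra,\qquad (a;z)_k=\prod_{j=0}^{k-1}(1-az^j).
\]
Rational functions of $z$ are expanded at $z=0$. Whenever a finite field $\FF_q$ is present, $t=q^{-1}$.

\section{Macdonald polynomials}\label{sec:mac}

\subsection{Affine Weyl group}

Consider triples $\mu=(b,\bar\mu,c)\in\ZZ\oplus\Lambda\oplus\QQ$. Put
\[
 \sa_0(\mu)=b-\la\theta,\bar\mu\ra,\quad \hat\alpha_0=(0,-\theta^\vee,-1),\qquad
 \sa_k(\mu)=\la\alpha_k,\bar\mu\ra,\quad \hat\alpha_k=(0,\alpha_k^\vee,0)
\]
for $1\le k\le r$, and $s_k\mu=\mu-\sa_k(\mu)\hat\alpha_k$ for $0\le k\le r$. These reflections belong to the extended affine Weyl group $\Lambda\rtimes W$. We write its translations as $x^\nu$, where $x$ is a loop variable. They act by
\begin{equation}\label{eq:transl}
 x^{-\nu}(b,\bar\mu,c)=\bigl(b,\ \bar\mu+b\nu,\ c+(\nu,\bar\mu)+\tfrac b2(\nu,\nu)\bigr),
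\end{equation}
and $s_0=x^{-\theta^\vee}s_\theta$. The \emph{height} $|\mu|=\la\rho,\bar\mu\ra-h^\vee c$ is $1$ on every $\hat\alpha_k$. It is preserved by elements of length zero.

Write $\nu\in\Lambda$ as $\bar w\nu^+$, with $\nu^+$ dominant and $\bar w\in W$ shortest. The shortest element of $x^\nu W$ is $w_\nu=x^\nu\bar w$. Choose a reduced expression
\begin{equation}\label{eq:word}
 w_\nu=s_{k_1}\cdots s_{k_l}\pi,\qquad \ell(\pi)=0,\qquad l=2\la\rho,\nu^+\ra-\ell(\bar w),
\end{equation}
and define $\gamma_j$, $c_j$, $y_j$ by
\begin{equation}\label{eq:y}
 -\pi^{-1}s_{k_l}\cdots s_{k_{j+1}}\hat\alpha_{k_j}=(0,\gamma_j,c_j),\qquad
 y_j=z^{c_j}t^{\la\rho,\gamma_j\ra}.
\end{equation}
For dominant $\nu$, the $y_j$ are the monomials $z_\alpha^{e}t^{h_\alpha}$ with $\alpha>0$ and $1\le e\le\la\alpha,\nu\ra$. For general $\nu$, take this list for $\nu^+$ and omit the monomials with $e=\la\alpha,\nu^+\ra$ and $\bar w\alpha<0$. In particular $c_j\ge1$.

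\subsection{Intertwiners}

Let $\Gr$ be the affine Grassmannian of $G$, with base point $o$. Let $\sI\subset G(\FF_q[[x]])$ be the inverse image of $B$. The Iwahori--Hecke algebra acts by convolution on finitely supported $\sI$-invariant functions on $\Gr(\FF_q)$. We denote its standard basis by $T_w$, and write $T_k=T_{s_k}$. Thus $(T_k-q)(T_k+1)=0$. A function is \emph{spherical} if it is $G(\FF_q[[x]])$-invariant, that is, if $T_1,\dots,T_r$ multiply it by $q$.

For $g\in\Gr(\FF_q)$ define $\tau(g)\in\Lambda$ by $g\in N(\FF_q((x)))\,x^{\tau(g)}o$, and put
\[
 \Sat(f)(\xi)=\sum_g f(g)\,t^{\la\rho,\tau(g)\ra}\xi^{\tau(g)}.
\]
On spherical functions this is the Satake transform, which is $W$-invariant. Evaluation at $\xi=z^{-\nu}t^{-\rho}$ means the substitution $\xi^\tau=z^{-(\nu,\tau)}t^{-\la\rho,\tau\ra}$. In particular $\Sat(f)(t^{-\rho})$ is the total mass of $f$.

Let $P_\nu(\xi)=\xi^\nu+\cdots$, for $\nu\in\Lambda^+$, be the Macdonald polynomials. They are $W$-invariant, and orthogonal for the weight
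$\prod_{\alpha\in\Phi}(\xi^{\alpha^\vee};z_\alpha)_\infty/(t\xi^{\alpha^\vee};z_\alpha)_\infty$.
Their coefficients lie in $\ZZ[t][[z]]$. For $\nu\in\Lambda$ put
\begin{equation}\label{eq:f}
 f_\nu=\prod_{j=1}^{l}\frac{(1-y_j)\,tT_{k_j}+(1-t)y_j}{1-ty_j}\;T_\pi 1_o,\qquad
 \kappa_\nu=t^{\ell(\bar w)}\prod_{j=1}^l\frac{1-ty_j}{1-t^{-1}y_j},
\end{equation}
with the operators ordered from left to right. The mass of $f_\nu$ is $1$.

In terms of $\mathsf T_k=t^{-1/2}T_k^{-1}$, the $j$-th operator is proportional to Cherednik's intertwiner $\mathsf T_{k_j}+(t^{-1/2}-t^{1/2})/(1-y_j)$. Hence the $f_\nu$ are the nonsymmetric Macdonald polynomials up to normalization, and we have the following.

\begin{Fact}[{\cite[\S3.3]{Cherednik}, \cite[Ch.~5]{Macdonald}, \cite{RY}}]\label{fact:mac}
The $f_\nu$ do not depend on the reduced expressions, and are linearly independent. If $s_k\nu=\nu$ with $k\ge1$, then $T_kf_\nu=qf_\nu$. For dominant $\nu$, the spherical functions in the span of the $f_{\nu'}$ \textup($\nu'\in W\nu$\textup) form a line, whose Satake transform is spanned by $P_\nu$.
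\end{Fact}

\subsection{Symmetrization}

For $\nu\in\Lambda^+$ define
\begin{equation}\label{eq:Delta}
 \Delta_\nu=\prod_{\alpha>0}
 \frac{1-z_\alpha^{\la\alpha,\nu\ra}t^{h_\alpha}}{1-t^{h_\alpha}}\cdot
 \frac{(t^{h_\alpha+1};z_\alpha)_{\la\alpha,\nu\ra}}{(z_\alpha t^{h_\alpha-1};z_\alpha)_{\la\alpha,\nu\ra}}.
\end{equation}

\begin{Lemma}\label{lem:sym}
For $\nu\in\Lambda^+$ we have
$\sum_{\nu'\in W\nu}\kappa_{\nu'}\Sat(f_{\nu'})(\xi)=\Delta_\nu P_\nu(\xi)/P_\nu(t^{-\rho})$.
\end{Lemma}

\begin{proof}
Let $f=\sum\kappa_{\nu'}f_{\nu'}$ and $k\ge1$. Suppose that $w_{s_k\nu'}=s_kw_{\nu'}$ is longer than $w_{\nu'}$, and let $y$ be the additional monomial \eqref{eq:y}. Then \eqref{eq:f} gives
\[
 \kappa_{\nu'}f_{\nu'}+\kappa_{s_k\nu'}f_{s_k\nu'}
 =\kappa_{\nu'}\frac{1-y}{1-qy}\,(1+T_k)f_{\nu'}.
\]
Together with Fact~\ref{fact:mac} this shows that $f$ is spherical, and that $\Sat(f)$ is a multiple of $P_\nu$. It remains to compute the mass of $f$.

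Let $\nu_-\in W\nu$ be antidominant. Let $u$ run over the shortest representatives of the cosets of its stabilizer in $W$, and let $u_0$ be the longest of them. The functions $T_uf_{\nu_-}$ form another basis of the same span. Their sum is spherical, of mass $\sum_u q^{\ell(u)}$. Only the term $\nu'=\nu$ of $f$ involves $T_{u_0}f_{\nu_-}$, and comparison of its coefficients shows that $f$ has mass
\[
 \kappa_\nu\prod_{\la\alpha,\nu\ra>0}
 \frac{1-z_\alpha^{\la\alpha,\nu\ra}t^{h_\alpha}}{1-z_\alpha^{\la\alpha,\nu\ra}t^{h_\alpha+1}}
 \cdot\sum_u t^{\ell(u_0)-\ell(u)}.
\]
The last sum equals $\prod_{\la\alpha,\nu\ra>0}(1-t^{h_\alpha+1})/(1-t^{h_\alpha})$, by the product formula for Poincar\'e polynomials of Weyl groups. We obtain $\Delta_\nu$.
\end{proof}

\section{Uhlenbeck spaces}\label{sec:uhl}

\subsection{Definition}

Let $\Gamma\subset\SL_2$ be a nontrivial finite subgroup, and $X\to\CC^2/\Gamma$ the minimal resolution. The exceptional divisor $Z=\bigcup_{i\in I}C_i$ is a tree of projective lines with $C_i\cdot C_j=-\bC_{ij}$. Let $\bar X=X\cup\ell_\infty$ be the orbifold obtained by resolving the origin of $[\PP^2/\Gamma]$.

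A \emph{framed $G$-bundle} is a $G$-bundle $E$ on $\bar X$ with a trivialization on the orbifold line $\ell_\infty$. Its holonomy at infinity is therefore trivial. The sheaf $\ad E(-\ell_\infty)$ has no $H^0$ and no $H^2$, by Serre duality and the positivity of $\ell_\infty$. We define the instanton number $n(E)$ by
\[
 \chi(\ad E(-\ell_\infty))=-2h^\vee n(E).
\]
It is the usual normalized second Chern number, and may be fractional if $G$ is not simply connected. The moduli space $\Bun^n$ is smooth of dimension $2nh^\vee$.

Choose an embedding $G\subset\SL(V)$, and let $\iota$ be its index, so that $c_2(E\times^GV)=\iota n(E)$. Let $\fM(m)$ be the affine type quiver variety with dimension vector $m\delta$, with framing $V$ at the vertex $0$, and with the stability parameter of $X$ in the level $0$ hyperplane. Its points are pairs $(F,\sum m_ap_a)$ of a framed vector bundle with $c_1(F)=0$ and an effective $0$-cycle on $X$, with $c_2(F)+\sum m_a=m$ \cite{KN,Na07}. The \emph{Uhlenbeck space} $\cU^n$ is the closure of $\Bun^n$ in $\fM(\iota n)$. Our results show that its intersection Betti numbers do not depend on $V$.

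There is a projective morphism $\varpi$ from $\cU^n$ to the affine quiver variety, and the dilation of $\CC^2$ contracts the latter to its origin. A pair lies over the origin if and only if $F$ is trivial on $\bar X\setminus Z$ and the cycle is supported on $Z$. We put
\[
 \fL^n=\{E\in\Bun^n\mid E\text{ is trivial on }\bar X\setminus Z\}.
\]
The trivialization is unique if it is required to extend the framing.

\subsection{Stalks}

All these varieties are defined over a number field. We use $\ell$-adic sheaves, and normalize $\IC$ to be perverse and pure of weight $0$. So it is $\overline\QQ_\ell[2nh^\vee](nh^\vee)$ on $\Bun^n$.

Let $\mathbf A_d$ be the stalk of $\IC$ at the origin of the Uhlenbeck space of $\CC^2$ with instanton number $d$. It is pure, because of the contracting action. For $d\ge1$ let $\mathbb E_d$ be the following multiset. The principal $\mathfrak{sl}_2$ of the Langlands dual Lie algebra $\mathfrak g^\vee$ acts on the degree $d$ part of the Langlands dual of the affinization of $\mathfrak g$, with highest weights $2e$, $e\in\mathbb E_d$. All $e$ are positive. If $G$ is simply laced, $\mathbb E_d$ consists of the exponents of $G$.

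\begin{Fact}[{\cite[Th.~7.10]{BFG}}]\label{fact:BFG}
The stalks $\mathbf A_d$ vanish in odd degrees, and
\[
 \sum_{d,j}\dim H^{-2j}(\mathbf A_d)\,t^jz^d=\prod_{d\ge1}\prod_{e\in\mathbb E_d}(1-t^{e+1}z^d)^{-1}.
\]
\end{Fact}

The next proposition says that the singularities of $\cU^n$ are those found on $\CC^2$. It is proved in \S\ref{sec:app}.

\begin{Proposition}\label{prop:local}
The points of $\cU^n$ are the pairs $(F,\iota\sum d_ap_a)$, where $F$ is a framed $G$-bundle, the $d_a$ are positive integers, and $n(F)+\sum d_a=n$. Let such a pair be rational over a field $K$ of characteristic $0$, the $p_a$ being distinct geometric points. Then the stalk of $\IC$ at it is isomorphic, as a graded Galois module, to
\[
 \overline\QQ_\ell[2n(F)h^\vee](n(F)h^\vee)\otimes\bigotimes_a\mathbf A_{d_a},
\]
where the Galois group permutes the factors as it permutes the $p_a$.
\end{Proposition}

\section{Modifications along the exceptional divisor}\label{sec:count}

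In this section we work over a finite field $\FF_q$ of characteristic prime to $|\Gamma|$, over which $X$ and all the $C_i$ are defined. Choose a root of the tree $I$. Every other vertex $i$ has a \emph{parent} $i^\uparrow$, and is called a \emph{child} of it. Put
\begin{equation}\label{eq:L}
 \mathscr L(z,t)=\sum_{(\nu_i)\in(\Lambda^+)^I}\ \prod_{i\in I}z^{(\nu_i,\nu_i)}\Delta_{\nu_i}
 \prod_{i\ne\text{root}}\frac{P_{\nu_i}(z^{-\nu_{i^\uparrow}}t^{-\rho})}{P_{\nu_i}(t^{-\rho})}.
\end{equation}
The last quotient is symmetric in $\nu_i$ and $\nu_{i^\uparrow}$ by Macdonald duality, so the choice of the root is immaterial. Our goal is the following.

\begin{Theorem}\label{thm:count}
We have $\sum_n\#\fL^n(\FF_q)\,t^{nh^\vee}z^n=\mathscr L(z,t)$.
\end{Theorem}

\subsection{Elementary modifications}

Fix $C=C_i$. Parahoric group schemes are equivariant under loop rotation, so their pull-backs by local equations of $C$ glue to group schemes on $\bar X$. Let $\cI$ be the one obtained from the Iwahori subgroup, and $\cP_k$ the one obtained from the minimal parahoric subgroup of type $k\in\{0,\dots,r\}$.

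An $\cI$-torsor is a $G$-bundle with a reduction to $B$ over $C$. It is also the same as a $\cP_k$-torsor with a section $\sigma$ of the associated $\PP^1$-bundle over $C$. Both are instances of the description of torsors under a dilatation \cite{MRR}. Replacing $\sigma$ by a different section $\sigma'$ is called an \emph{elementary modification} of type $k$ and \emph{multiplicity} $m=\sigma\cdot\sigma'$. An element $\pi$ of length zero normalizes the Iwahori subgroup, so we can also change local frames by $\pi$. Neither operation changes the bundle off $C$.

To a framed $\cI$-torsor $E$ we attach $\mu(E)=(2,\bar\mu,n(E))$. Here $\bar\mu$ is the degree of the $T$-bundle on $C$, so that the line bundle of a root $\alpha$ has degree $\la\alpha,\bar\mu\ra$. The conormal bundle of $C$ has degree $2$. Hence the line bundle of the $k$-th simple affine root has degree $\sa_k(\mu)$, and $\sigma^2=-\sa_k(\mu)$.

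\begin{Lemma}\label{lem:step}
An elementary modification of type $k$ and multiplicity $m$ changes $\mu$ to $s_k\mu-m\hat\alpha_k$. The change of frames by $\pi$ changes $\mu$ to $\pi^{-1}\mu$.
\end{Lemma}

\begin{proof}
Let $\mu'$ be the new value. From $(\sigma-\sigma')^2=0$ we get $\sa_k(\mu')=-\sa_k(\mu)-2m$. The line bundles attached to characters of $\cP_k$ do not change. This gives the first two components of $\mu'$.

For the third, it suffices to compare heights. Let $\ad^\cI E\subset\ad E$ be the sheaf of infinitesimal automorphisms of the $\cI$-torsor. The quotient is filtered by line bundles on $C$ of degrees $-\la\alpha,\bar\mu\ra$, $\alpha>0$. Therefore
\[
 \chi(\ad^\cI E(-\ell_\infty))=2|\mu|-\tfrac12\#\Phi.
\]
On the other hand $\ad^\cI E$ is a subsheaf of the corresponding sheaf for the $\cP_k$-torsor, and the quotient is the normal bundle of $\sigma$. So the Euler characteristic changes by $\sa_k(\mu')-\sa_k(\mu)$. Thus $|\mu'|=|\mu|-\sa_k(\mu)-m$, as required.

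For $\pi$, the first two components are read off from the $T$-bundle. The sheaf $\ad^\cI E$ does not change, and hence neither does the height.
\end{proof}

We need a local version. Let $K$ be the function field of $C$, and identify the completed local ring of $X$ at $C$ with $K[[x]]$. For a closed point $p\in C$, let $K_p$ be the completion of $K$ and $q_p=q^{\deg p}$. We give $K_p$ the Haar measure in which the ring of integers has volume $1$.

Consider an $\cI$-torsor on $\Spec\hat\cO_{X,p}$ with a frame over $K_p[[x]]$. It has a \emph{local degree} $\mu_p=(b_p,\bar\mu_p)$. Here $b_p$ is the order at $p$ of $x$ as a section of the conormal bundle, and $\bar\mu_p$ is the order of the frame as a section of the $T$-bundle. For a global torsor with a frame over $K[[x]]$, the sum $\sum_p\mu_p\deg p$ is $(2,\bar\mu)$.

Let $u_k$ be the $k$-th simple affine root subgroup. Multiplying the frame by $u_k(a)\dot s_k$, with $a\in K_p$, parametrizes the local sections $\sigma'\ne\sigma$. In a trivialization of the $\PP^1$-bundle in which $\sigma=\infty$, the section $\sigma'$ is $\epsilon a+a_0$, where $\epsilon$ has order $\sa_k(\mu_p)$. The local multiplicity $m_p$ is its order of pole. This gives the following.
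\begin{itemize}
\item[(a)] The local degree changes by the first two components of the formula in Lemma~\ref{lem:step}, with $m_p$ in place of $m$.
\item[(b)] The set of $a$ with a given $m_p$ has volume $q_p^{\sa_k(\mu_p)+m_p}$, multiplied by $1-q_p^{-1}$ if $m_p>0$.
\item[(c)] If $m_p>0$, then $\sigma'(p)=\sigma(p)$. On the set where $m_p=0$, the point $\sigma'(p)$ is equidistributed among the $q_p$ points other than $\sigma(p)$.
\end{itemize}

\subsection{Chains}\label{subsec:chains}

Write $K_i$, $x_i$ for the objects attached to $C_i$. A $G$-bundle trivialized off $Z$ is determined by its lattices at the generic points of the $C_i$, since $G$-bundles on a smooth surface extend uniquely across finite sets. So $\bigsqcup_n\fL^n(\FF_q)$ is identified with $\prod_i\Gr(K_i)$.

Decompose each factor into Iwahori orbits. The orbit of $x^\nu o$ is an affine space, with coordinates given by
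\[
 (a_1,\dots,a_l)\mapsto u_{k_1}(a_1)\dot s_{k_1}\cdots u_{k_l}(a_l)\dot s_{k_l}\dot\pi\,o
\]
in the notation \eqref{eq:word}. Fix $(\nu_i)\in\Lambda^I$, and a point $a$ of the product of the corresponding orbits. We build its bundle from the trivial one, treating the curves one at a time, with children before parents.

When the turn of $C_i$ comes, the current bundle is still trivialized at the generic point of $C_i$. The constant subgroup $B$ thus defines a reduction over $C_i$. Apply the elementary modifications prescribed by $a$, then apply $\pi$, and forget the reduction. Let $m_{ij}=\sum_pm_{ij,p}\deg p$, for $1\le j\le l$, be the multiplicities.

If $i$ is not the root, restrict the resulting bundle to the formal neighborhood in $C_{i^\uparrow}$ of the point $C_i\cap C_{i^\uparrow}$. We get a point $g_i\in\Gr(\FF_q)$, and we put $\tau_i=\tau(g_i)$. When the turn of $C_{i^\uparrow}$ comes, the initial local degree at this point has second component $-\tau_i$. At points of $C_{i^\uparrow}$ that lie on no child, the second component is $0$. So the initial degree along $C_i$ is
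\begin{equation}\label{eq:initial}
 \bar\mu_i=-\sum_{i'\text{ child of }i}\tau_{i'}.
\end{equation}
By Lemma~\ref{lem:step}, the stage at $C_i$ changes $\mu$ to
\begin{equation}\label{eq:final}
 \mu'=w_{\nu_i}^{-1}\mu+\sum_jm_{ij}\,(0,\gamma_{ij},c_{ij}),
\end{equation}
where $\gamma_{ij}$, $c_{ij}$ are given by \eqref{eq:y} for $\nu_i$. By \eqref{eq:transl}, the final bundle has instanton number
\begin{equation}\label{eq:n}
 n(a)=\sum_i\Bigl((\nu_i,\nu_i)+(\nu_i,\bar\mu_i)+\sum_jc_{ij}m_{ij}\Bigr).
\end{equation}

The point $g_i$ lies in the closure of the orbit of $x^{\nu_i}o$, so $\tau_i$ is in the convex hull of $W\nu_i$. Hence
\[
 n(a)\ge\tfrac12\sum_{i,j}\bC_{ij}(\nu_i^+,\nu_j^+)+\sum_{i,j}m_{ij}.
\]
As $\bC$ is positive definite, only finitely many discrete data occur for a given $n$, independently of $q$. Thus the bundles in $\fL^n$ are parametrized, in all characteristics at once, by finitely many schemes of finite type, which are towers of spaces of sections of $\PP^1$-bundles.

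\subsection{From sums to integrals}

The construction above is local on $Z$. Therefore it makes sense when the coordinates $a$ lie in the rings of adeles $\bA_i$ of $K_i$, and it produces numbers $m_{ij,p}$ and coweights $\tau_i$. We define $n(a)$ for adelic $a$ by \eqref{eq:initial} and \eqref{eq:n}. Give $\bA_i$ the measure in which $\bA_i/K_i$ has volume $1$. Since $C_i\cong\PP^1$, it is $q$ times the product of the local measures.

\begin{Lemma}\label{lem:tamagawa}
Fix $(\nu_i)$ and $n$. The number of rational points $a$ with $n(a)=n$ equals the volume of the set of adelic points $a$ with $n(a)=n$.
\end{Lemma}

\begin{proof}
For a cycle $Z'\ge Z$ supported on $Z$, let $\mathcal N_{Z'}$ be the sheaf of sections of $G$ over $Z'$ whose restriction to $Z$ lies in $N$. We first show that $H^1(Z',\mathcal N_{Z'})$ is trivial for arbitrarily large $Z'$.

Identify cycles with elements of the root lattice of $\bC$. Then $Z$ is a positive root. Starting from $Z$, add one curve at a time, passing through positive roots, until the highest root $Z_0$ is reached. Continue through cycles $kZ_0+\beta$, where $\beta$ runs through a chain of positive roots from a simple root to $Z_0$. Whenever we pass from $Z'$ to $Z'+C$, we have $Z'\cdot C\le1$. So the kernel $\mathfrak g\otimes\cO(-Z')|_C$ of $\mathcal N_{Z'+C}\to\mathcal N_{Z'}$ has no $H^1$. The sheaf $\mathcal N_Z$ is filtered by copies of $\cO_Z$, and $H^1(\cO_Z)=0$. The claim follows by induction.

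Take such a $Z'$ large enough. The generic stalks of $\mathcal N_{Z'}$ are the points of split unipotent groups $U_i$ over $K_i$, and $U_i$ acts transitively on the orbit of $x^{\nu_i}o$. Its stabilizer $U_i'$ is again split unipotent. Write $U(K)=\prod U_i(K_i)$ and $U(\bA)=\prod U_i(\bA_i)$, and similarly for $U'$. Let $U(\mathbb O)\subset U(\bA)$ be the product of the completed stalks of $\mathcal N_{Z'}$ at the closed points of $Z$. The vanishing of $H^1$ says that $U(\bA)=U(\mathbb O)U(K)$.

Let $\phi$ be the characteristic function of $\{a\mid n(a)=n\}$ on $U(\bA)/U'(\bA)$. It is invariant under $U(\mathbb O)$. Indeed, an element of the stalk at $p$ lifts to an automorphism of the trivial bundle on $\Spec\hat\cO_{X,p}$, which preserves the constant $B$-reductions and transports the whole chain of modifications. So it preserves the $m_{ij,p}$. It moves $g_i$ by an element of $N(\FF_q[[x]])$, so it also preserves $\tau_i$.

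It follows that $u\mapsto\sum_{\gamma\in U(K)/U'(K)}\phi(u\gamma)$ is constant on $U(\bA)$. Integrate it over $U(\bA)/U(K)$ and unfold. Both $U(\bA)/U(K)$ and $U'(\bA)/U'(K)$ have Tamagawa volume $1$, and the invariant volume form on the orbit is $da_1\cdots da_l$. The assertion follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}

By Lemma~\ref{lem:tamagawa}, the contribution of $(\nu_i)\in\Lambda^I$ is the integral of $(zt^{h^\vee})^{n(a)}$ over adelic points. Consider the stage at one curve $C_i$, the coordinates of the earlier stages being fixed. We drop the index $i$.

Let $\mu=\mu_0,\mu_1,\dots,\mu_l$ be defined by the recursion of Lemma~\ref{lem:step}, and $\mu'=\pi^{-1}\mu_l$. By (a) and (b), the set of coordinates with prescribed $m_{j,p}$ has volume
\[
 \prod_jq^{1+\sa_{k_j}(\mu_{j-1})+m_j}\prod_{m_{j,p}>0}(1-q_p^{-1})
 =q^{\,l+|\mu|-|\mu'|}\prod_{m_{j,p}>0}(1-q_p^{-1}).
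\]
Multiply this by $(zt^{h^\vee})^{c'-c}$, where $c$ and $c'$ are the last components of $\mu$ and $\mu'$. The terms involving $h^\vee$ cancel. Using \eqref{eq:transl}, \eqref{eq:word} and \eqref{eq:final}, we get
\begin{equation}\label{eq:weight}
 z^{(\nu,\nu)}\,t^{\ell(\bar w)}\cdot z^{(\nu,\bar\mu)}t^{-\la\rho-\bar w\rho,\bar\mu\ra}\cdot
 \prod_{j,p}y_j^{m_{j,p}\deg p}\prod_{m_{j,p}>0}(1-q_p^{-1}).
\end{equation}
Sum over the $m_{j,p}$. With $\zeta(y)=1/(1-y)(1-qy)$, the zeta function of $\PP^1$, each $j$ gives
\[
 \prod_p\frac{1-(ty_j)^{\deg p}}{1-y_j^{\deg p}}=\frac{\zeta(y_j)}{\zeta(ty_j)}=\frac{1-ty_j}{1-qy_j}.
\]
So the total is $z^{(\nu,\nu)}\kappa_\nu\cdot z^{(\nu,\bar\mu)}t^{-\la\rho-\bar w\rho,\bar\mu\ra}$.

We must also record the point $g_i$, on which the stage at the parent depends. It is determined by the coordinates at $p=C_i\cap C_{i^\uparrow}$. The restrictions to $C_{i^\uparrow}$ of the successive $\cI$-torsors form a gallery in the affine flag variety, starting at the base point. By (c) and \eqref{eq:weight}, its $j$-th step stays put with weight $(1-t)y_j/(1-y_j)$, and moves to each of the $q$ other points of the line of type $k_j$ with weight $t$. After division by the total weight $(1-ty_j)/(1-y_j)$, this is convolution with the $j$-th operator in \eqref{eq:f}. Hence $g_i$ is distributed according to $f_{\nu_i}$.

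By \eqref{eq:initial}, the parent depends on $g_i$ through the factor $z^{-(\nu,\tau_i)}t^{\la\rho-\bar w\rho,\tau_i\ra}$, where $\nu=\bar w\nu^+$ now denotes $\nu_{i^\uparrow}$. Its average is
\[
 \Sat(f_{\nu_i})\bigl(\bar w\cdot z^{-\nu^+}t^{-\rho}\bigr).
\]
The contribution of $(\nu_i)$ is therefore the product of these averages over all $i$ other than the root, times $\prod_iz^{(\nu_i,\nu_i)}\kappa_{\nu_i}$.

Finally, sum each $\nu_i$ over its $W$-orbit, starting from the leaves. For a leaf, Lemma~\ref{lem:sym} gives $\Delta_{\nu_i^+}P_{\nu_i^+}(z^{-\nu^+}t^{-\rho})/P_{\nu_i^+}(t^{-\rho})$. This depends on the label $\nu$ of the parent only through $\nu^+$, because Macdonald polynomials are $W$-invariant. So the lemma applies in turn to each vertex whose children have been summed. At the root we use it with $\xi=t^{-\rho}$. The result is \eqref{eq:L}. \qed

\section{Intersection cohomology}\label{sec:main}

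\subsection{Poincar\'e polynomials}

\begin{Theorem}\label{thm:main}
Let $G$ be a simple group and $X$ an ALE space of any type. Then $\IH^*(\cU^n)$ vanishes in odd degrees, and
\[
 \sum_{n,j}\dim\IH^{2nh^\vee-2j}(\cU^n)\,t^jz^n
 =\frac{\mathscr L(z,t)}{\prod_{d\ge1}\prod_{e\in\mathbb E_d}(1-t^{e+1}z^d)(1-t^ez^d)^{\#I}},
\]
where $\mathscr L$ is given by \eqref{eq:L} and \eqref{eq:Delta}.
\end{Theorem}

\begin{proof}
We work up to a fixed order in $z$. The contracting action gives
\[
 H^k(\cU^n,\IC)\cong H^k(\varpi^{-1}(0),\IC).
\]
The left side has weights $\ge k$. The right side has weights $\le k$, since $\varpi^{-1}(0)$ is projective. So both are pure of weight $k$ \cite{BBD}, and it suffices to compute the virtual Frobenius module $\sum_k(-1)^kH^k(\varpi^{-1}(0),\IC)$.

Two constructible sheaves whose stalks are isomorphic as Galois modules at every scheme point are isomorphic on the pieces of some stratification. So Proposition~\ref{prop:local} computes the Frobenius traces of $\IC$ modulo almost every prime. Fix such a prime. By the last paragraph of \S\ref{subsec:chains}, we may also assume that the points of the reduction of $\fL^n$ are the bundles counted in Theorem~\ref{thm:count}.

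Write the series $\sum_d[\mathbf A_d]z^d$ as $\prod_{d,\epsilon}(1-\epsilon z^d)^{-a(d,\epsilon)}$, with coefficients in the group ring of Frobenius eigenvalues $\epsilon$, and with $a(d,\epsilon)\in\ZZ$. The fiber $\varpi^{-1}(0)$ consists of a point of some $\fL^{n'}$ and a cycle on $Z$. By the trace formula and Theorem~\ref{thm:count}, the generating series of the traces of Frobenius over $\FF_q$ is
\[
 \mathscr L(z,q^{-1})\prod_{d,\epsilon}\prod_{p\in Z}\bigl(1-(\epsilon z^d)^{\deg p}\bigr)^{-a(d,\epsilon)}
 =\mathscr L(z,q^{-1})\prod_{d,\epsilon}\bigl((1-\epsilon z^d)(1-q\epsilon z^d)^{\#I}\bigr)^{-a(d,\epsilon)}.
\]
This holds for all finite extensions of the residue field. Hence the coefficients of $\mathscr L$, which are rational functions of $t$, are Laurent polynomials, and the formula is an identity of virtual Frobenius modules.

Now replace each eigenvalue of weight $w$ by $t^{-w/2}$. By purity and Fact~\ref{fact:BFG}, the product $\prod(1-\epsilon z^d)^{-a(d,\epsilon)}$ becomes $\prod(1-t^{e+1}z^d)^{-1}$. So we obtain the right hand side of the theorem. It involves only integral powers of $t$, and therefore there is no odd cohomology.
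\end{proof}

\subsection{The middle degree}

\begin{Theorem}\label{thm:nahm}
We have $\IH^k(\cU^n)=0$ for $k>2nh^\vee$, and \eqref{eq:nahm} holds. Moreover $\dim\fL^n\le nh^\vee$, and the number of irreducible components of $\fL^n$ of dimension $nh^\vee$ is the coefficient of $z^n$ in \eqref{eq:nahm}.
\end{Theorem}

\begin{proof}
Write $P_\nu=\sum_\tau c_\tau\xi^\tau$. For dominant $\nu'$ we have
\[
 z^{(\nu,\nu')}t^{\la\rho,\nu\ra}P_\nu(z^{-\nu'}t^{-\rho})
 =\sum_\tau c_\tau\,z^{(\nu',\nu-\tau)}t^{\la\rho,\nu-\tau\ra}\in1+t\,\ZZ[[z,t]],
\]
since $\nu-\tau$ is a sum of positive coroots. So the factor of an edge $\{i,j\}$ in \eqref{eq:L} lies in $z^{-(\nu_i,\nu_j)}(1+t\,\ZZ[[z,t]])$. Also $\Delta_\nu\in\ZZ[[z,t]]$. At $t=0$ only the roots with $h_\alpha=1$ contribute to it, and these are the simple roots. Thus
\[
 \Delta_\nu|_{t=0}=\prod_{\alpha\text{ simple}}(z_\alpha;z_\alpha)_{\la\alpha,\nu\ra}^{-1}.
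\]
Hence $\mathscr L$ has no negative powers of $t$, and $\mathscr L(z,0)$ is the right hand side of \eqref{eq:nahm}. The denominator in Theorem~\ref{thm:main} is $1$ at $t=0$, which proves the first assertion. The second follows from Theorem~\ref{thm:count}, by taking the leading term in $q$.
\end{proof}

At the other extreme we get a theta function divided by an eta product.

\begin{Corollary}
We have
\[
 \sum_n\dim\IH^*(\cU^n)\,z^n=
 \frac{\sum_{(\nu_i)\in\Lambda^I}z^{\frac12\sum_{i,j}\bC_{ij}(\nu_i,\nu_j)}}
 {\prod_{d\ge1}(1-z^d)^{(\#I+1)\#\mathbb E_d}}.
\]
\end{Corollary}

\begin{proof}
At $t=1$ we have $P_\nu=\sum_{\nu'\in W\nu}\xi^{\nu'}$ and $\Delta_\nu=\#W\nu$. Unfold the sums in \eqref{eq:L}, starting from the root.
\end{proof}

\begin{Remark}
Let $G$ be simply laced and adjoint, with Coxeter number $h$, and let $h_X$ be the Coxeter number of $\bC$. The asymptotics of Nahm sums \cite{Zagier}, together with the dilogarithm identity for pairs of Dynkin diagrams \cite{Nakanishi}, show that the logarithm of \eqref{eq:nahm} at $z=e^{-\varepsilon}$ is asymptotic to $\pi^2c/6\varepsilon$, where
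\[
 c=\frac{r\cdot\#I\cdot h_X}{h+h_X}.
\]
This is the effective central charge required of a vertex algebra whose vacuum character is the middle intersection cohomology.
\end{Remark}

\section{Examples}\label{sec:ex}

\subsection{Classical groups}

For orthogonal and symplectic $G$, the space $\cU^n$ lies in the affine type $\sigma$-quiver variety described in \cite[Appendix~A]{Na25}. It is singular in general.

\begin{Example}
Let $G=\operatorname{Sp}(2r)$. Then $\Lambda^+$ is the set of partitions with at most $r$ parts, and \eqref{eq:nahm} reads
\[
 \sum_{(\lambda^i)_{i\in I}}
 \frac{z^{\sum_{i,j}\bC_{ij}\sum_a\lambda^i_a\lambda^j_a}}
 {\prod_i(z;z)_{2\lambda^i_r}\prod_{a<r}(z^2;z^2)_{\lambda^i_a-\lambda^i_{a+1}}}.
\]
\end{Example}

\subsection{Comparison with quiver varieties}

For $G=\PGL_N$, the right hand side of \eqref{eq:nahm} is the sum given in \cite{KNS} for the level $N$ parafermions of the affine Lie algebra of $X$. This is what the unitary theory leads one to expect. The following checks involve all degrees, and test the trivalent vertex.

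\begin{Example}
Let $G=\PGL_2$. Write $\nu_i=n_i\omega$, where $\omega$ is the fundamental coweight, and regard $\mathbf n=(n_i)$ as an element of the root lattice $Q$ of $\bC$. The term of $\mathbf n$ in \eqref{eq:L} begins with
\[
 z^{\frac14\sum\bC_{ij}n_in_j}\,(1+t)^{k},
\]
where $k$ is the number of connected components of the support of $\mathbf n$. Indeed, at lowest order each vertex of the support contributes $1+t$, and each edge of the support contributes $(1+t)^{-1}$. The class of $\mathbf n$ in $Q/2Q$ is a topological invariant of the framed bundle, so the formula can be read class by class.

(1) At order $z^{1/2}$, each positive root contributes $1+t$. The corresponding moduli spaces are copies of $T^*\PP^1$.

(2) Let $X$ be of type $\mathrm D_4$, and consider at order $z$ the class of the sum of two outer simple roots. It contains three nonnegative vectors of square length $4$. They contribute
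\[
 (1+t)^2+(1+t)+(1+t)=3+4t+t^2.
\]
The moduli space is the quiver variety of finite type $\mathrm D_4$ attached to the zero weight space of $\CC^8\otimes\CC^8$. Its Betti numbers $3,4,1$ are the zero weight multiplicities of the three irreducible summands, in agreement with our formula.
\end{Example}

\appendix
\section{ADHM description and local structure}\label{sec:app}

We prove Proposition~\ref{prop:local}. All fields have characteristic $0$.

\subsection{Complexes}

Let $\mathbb Y$ be the scheme of semistable solutions of the ADHM equations, and $H$ the gauge group, so that $\fM(m)=\mathbb Y/\!\!/H$. The monad of \cite{KN} attaches to a family of solutions a framed perfect complex on $\bar X$. We use two of its properties.

First, the closed orbit over $(F,\sum m_ap_a)$ corresponds to the complex
\[
 \cE_0=F\oplus\bigoplus_a\cO_{p_a}^{\oplus m_a}[-1].
\]
See \cite[\S9]{KN} and \cite{Na07}.

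Second, the deformations of a point of $[\mathbb Y/H]$ are the same as the deformations of its framed complex. On $\PP^2$ this is Drinfeld's description of the ADHM stack by framed perverse coherent sheaves \cite[\S5]{BFG}. The case of $[\PP^2/\Gamma]$ is its equivariant version. The monad on $\bar X$ is the image of the monad on $[\PP^2/\Gamma]$ under the derived McKay equivalence \cite{KV}, which is the identity away from $Z$ and commutes with base change.

\begin{Lemma}
Consider a family of solutions over a noetherian scheme $S$. Let $\Omega\subset\bar X\times S$ be the open set on which its complex is a vector bundle. A $G$-structure on $\Omega$ compatible with the framing is unique if it exists, and its existence is a closed condition on $S$.
\end{Lemma}

\begin{proof}
A $G$-structure is a section of a bundle with affine fiber $\GL(V)/G$. Pull the complex back to $\PP^2\setminus\{0\}$, and change the compactification to $\PP^1\times\PP^1$, framed along the two lines at infinity. Let $\Omega_1$ be the union of the vertical lines, not passing through $0$, on which the complex is a trivial vector bundle. Define $\Omega_2$ in the same way by horizontal lines. The framing trivializes the bundle on each of these open sets. Let $g$ be the transition function.

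A $G$-structure is constant along the lines. So on $\Omega_1\cup\Omega_2$ it is unique, and it exists if and only if $g$ takes values in $G$. This is a condition on the Taylor coefficients of $g$ at $(\infty,\infty)$, and hence is closed.

The complement of $\Omega_1\cup\Omega_2$ has finite fibers over $S$. So the $G$-structure extends, and it is $\Gamma$-invariant by uniqueness. Thus it descends to $\Omega\setminus(Z\times S)$. Embed $\GL(V)/G$ as a closed subvariety of a representation. The structure extends across $Z$ if and only if its polar part vanishes. Locally on $S$, this is again a condition on Taylor coefficients, taken at a general point of each $C_i$.
\end{proof}

Let $\mathbb Y_G\subset\mathbb Y$ be the closed subscheme so defined, and $\tilde\cU=\mathbb Y_G/\!\!/H$. Its points are the pairs $(F,\sum m_ap_a)$ in which $F$ is a framed $G$-bundle. It contains $\Bun^n$ as the open subset where the cycle is empty, and $\cU^n$ is the closure of this subset.

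The same construction on $\PP^2$ gives schemes $\tilde\cU_{\CC^2}(m)$. In such a scheme the closure of the locus of bundles is empty unless $m=\iota d$ for an integer $d$. In that case it is the image of the Uhlenbeck space of \cite{BFG} under a finite bijective morphism, so its $\IC$ stalk at the origin is $\mathbf A_d$.

\subsection{Proof of Proposition~\ref{prop:local}}

Let $y=(F,\sum m_ap_a)\in\tilde\cU(K)$, where now the $p_a$ are closed points of $X_K$, with residue fields $K_a$. We may assume that the fibers $F_{p_a}$ are trivial torsors. Indeed, they become trivial over the function field of the geometrically integral variety $\prod\Res_{K_a/K}F_{p_a}$, and the Galois group of this field surjects onto that of $K$.

Put $\tilde\cU'=\prod_a\Res_{K_a/K}\tilde\cU_{\CC^2}(m_a)$ and $\mathsf t=H^1(\ad F(-\ell_\infty))$. We will construct an isomorphism
\begin{equation}\label{eq:formal}
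 \hat\cO_{\tilde\cU,y}\cong\hat\cO_{\tilde\cU'\times\mathsf t,\,0}
\end{equation}
which matches the complements of the loci of bundles. Then the closures of the loci of bundles also have isomorphic completions, because these rings are excellent. By \cite[Cor.~2.6]{Artin}, the closures have a common \'etale neighborhood with residue field $K$. As $\dim\mathsf t=2n(F)h^\vee$, the proposition follows.

Let $\cE_0$ be the complex of $y$. Let $\cE_0'$ be the complex on $\bigsqcup\PP^2_{K_a}$ attached to the origin of $\tilde\cU'$. Let $\cN$ be the henselization of $X_K$ at the points $p_a$. Local coordinates identify it with the henselization of $\bigsqcup\PP^2_{K_a}$ at the origins. Since $F$ is trivial on $\cN$, we can identify $\cE_0|_\cN$ with $\cE_0'|_\cN$, together with their $G$-structures. Both complexes have the automorphism group $H_0=\prod\Res_{K_a/K}\GL_{m_a}$, which is linearly reductive.

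Below, all deformations are $H_0$-equivariant, over Artin local $K$-algebras with an $H_0$-action. They carry a $G$-structure off the points $p_a$. We write $\Def$ for the space of first order deformations. We claim the following.
\begin{enumerate}
\item Suppose we are given a deformation of $\cE_0|_\cN$ over $A$, and an extension of it to $\bar X$ over a quotient of $A$. Then the extension lifts to $A$.
\item There is an exact sequence $0\to\mathsf t\to\Def(\cE_0)\to\Def(\cE_0|_\cN)\to0$, and $H_0$ acts trivially on $\mathsf t$.
\end{enumerate}

Put $P=\{p_a\}$. By \'etale descent, extending a deformation from $\cN$ to $\bar X$ amounts to extending a $G$-bundle from $\cN\setminus P$ to a framed $G$-bundle on $\bar X\setminus P$. This problem is governed by the mapping fiber of
\[
 R\Gamma(\bar X\setminus P,\ad F(-\ell_\infty))\to R\Gamma(\cN\setminus P,\ad F).
\]
By excision, it is also the fiber of $R\Gamma(\bar X,\ad F(-\ell_\infty))\to\Gamma(\cN,\ad F)$. Its $H^2$ is $H^2(\ad F(-\ell_\infty))=0$. Together with linear reductivity, this gives (1).

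Its $H^1$ is an extension of $\mathsf t$ by $\Gamma(\cN,\ad F)$. The subspace $\Gamma(\cN,\ad F)$ changes the gluing by first order automorphisms which extend over $\cN$, so it acts trivially on isomorphism classes. The space $\mathsf t$ consists of deformations of $F$, and injects into $H^1(\bar X\setminus P,\ad F(-\ell_\infty))$. This gives (2). The same statements hold for $\cE_0'$, with $\mathsf t$ replaced by $H^1(\PP^2,\cO(-1))\otimes\mathfrak g=0$.

Let $R$ and $R'$ be the complete local rings of Luna slices at $\cE_0$ and $\cE_0'$. They carry the equivariant miniversal deformations. Their rings of $H_0$-invariants are $\hat\cO_{\tilde\cU,y}$ and $\hat\cO_{\tilde\cU',0}$.

Restrict the family over $R$ to $\cN$, and extend it to a deformation of $\cE_0'$, using (1) order by order. We get an equivariant map $\Spf R\to\Spf R'$ which matches the families on $\cN$. By (2), its differential is surjective with kernel $\mathsf t$. Add invariant functions whose differentials are coordinates on $\mathsf t$. This gives an equivariant map
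\[
 \Psi\colon\Spf R\to\Spf R'\times\hat{\mathsf t}
\]
which is bijective on tangent spaces, where $\hat{\mathsf t}$ is the completion of $\mathsf t$ at $0$.

In the other direction, start from the inverse of this differential, and apply (1) to the family on $\cN$ over $\Spf R'\times\hat{\mathsf t}$. We get a map back to $\Spf R$, again bijective on tangent spaces. Both maps are surjective on rings. A surjective endomorphism of a noetherian ring is bijective, so $\Psi$ is an isomorphism.

The locus where a complex $\cE$ is not a bundle is the support of the finite module $\mathcal H^1(\cE)\oplus\mathcal H^1(\cE^\vee)$. This module commutes with base change, and is computed on $\cN$. So $\Psi$ matches these loci. Taking $H_0$-invariants gives \eqref{eq:formal}. \qed

\end{document}
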